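\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Components of general type and horseshoe surgery]{Degenerations with a component of general type and horseshoe surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32G05; Secondary 14D06, 32J10, 32J17, 37F80}
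\keywords{Degenerations, plurigenera, Moishezon morphisms, non-K\"ahler threefolds, holomorphic horseshoes}

\begin{abstract}
This paper disproves, in every dimension at least three, Koll\'ar's conjecture that a degeneration with one central component of general type is a Moishezon morphism with general fibers of general type. We construct a semi-stable degeneration with such a component whose smooth fibers are threefolds with no nonconstant meromorphic function and no nonzero pluricanonical form. The tool is a surgery along the lamination attached to a holomorphic horseshoe.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: main results and background}

A compact complex manifold of general type is Moishezon, and a basic problem of deformation theory is how far this automatic algebraicity spreads in a family. S.~Rao and I-H.~Tsai \cite[Theorem 1.2.(ii)]{RT} proved the invariance of plurigenera for a family of varieties with canonical singularities, uncountably many of which are of general type, by showing that such a family is a Moishezon morphism. Prompted by their work, J.~Koll\'ar proposed that one component of one fiber should be enough.

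\begin{con}[{Koll\'ar, \cite[Conjecture 4]{K2}}]\label{conj}
Let $\cX$ be a complex manifold and $\pi:\cX\to\Delta$ a proper morphism to a disk. If an irreducible component of $X_0:=\pi^{-1}(0)$ is of general type, then, after shrinking $\Delta$, the morphism $\pi$ is Moishezon and all the other fibers are of general type.
\end{con}

Here a morphism is \emph{Moishezon} if it is bimeromorphic to a projective morphism; its fibers are then Moishezon spaces. In what follows $\Delta\subset\CC$ is a disk centered at $0$, which we shrink when needed. A \emph{semi-stable degeneration} is a proper surjective morphism $\pi:\cX\to\Delta$ from a complex manifold, with connected fibers $X_t$, which is a submersion over $\Delta\setminus\{0\}$ and whose central fiber is a reduced divisor with simple normal crossings. We write $a$, $\kappa$ and $P_m$ for the algebraic dimension, the Kodaira dimension and the $m$-genus, and $B$ for the open unit bidisk in $\CC^2$.

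\subsection{Statement of the main results}
Both assertions of Conjecture \ref{conj} fail, and for threefolds they fail as badly as possible.

\begin{mthm}\label{main}
There is a semi-stable degeneration $\pi:\cX\to\Delta$ of compact complex threefolds such that:
\begin{enumerate}[$(i)$]
\item one component of $X_0$ is a projective manifold of general type, and all the components of $X_0$ but one are projective;
\item $a(X_t)=0$ for every $t\ne0$;
\item for every $t\neq 0$ there is a locally biholomorphic map $\PP^1\times B\to X_t$. In particular $P_m(X_t)=0$ for all $m\ge1$.
\end{enumerate}
\end{mthm}

\begin{cor}\label{cor-n}
Conjecture \ref{conj} is false in every relative dimension $n\geq3$. More precisely, there is a semi-stable degeneration of $n$-folds with $\kappa=-\infty$ and $a=n-3$ whose central fiber has a projective component of general type.
\end{cor}

The construction also shows that these invariants cannot be read off from a dense open subset in the classical topology.

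\begin{cor}\label{cor-open}
There are a smooth projective threefold of general type and a smooth compact complex threefold with $a=0$ and $\kappa=-\infty$ which contain biholomorphic dense open subsets.
\end{cor}

The three statements are proved in Subsection \ref{proofs}. One component of our central fiber has algebraic dimension zero. Thus we do not settle Conjecture \ref{conj} under the extra assumption that all the components of $X_0$ are Moishezon, and in particular not for smooth $X_0$.

\subsection{Strategy of the proof}
We start from a projective degeneration and alter it away from the component of general type. There are three steps.

The \emph{first} step is a surgery (Theorem \ref{surgery}). Let $f$ be a holomorphic horseshoe map on a finite union $U$ of three-dimensional polydisks, expanding one direction and contracting two. Let $K^+$ and $K^-$ be the sets of points with infinitely many forward, respectively backward, iterates. The orbit spaces $(U\setminus K^+)/f$ and $(U\setminus K^-)/f$ share a dense open subset. Its complement is a compact lamination by curves in the first space and a compact lamination by surfaces in the second. So a threefold containing the first space can be modified to contain the second. A fixed point argument shows that the surgery persists in families.

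The \emph{second} step is to find a horseshoe near a curve $C$ in a threefold $V$ of general type (Theorem \ref{existence}). We take the bidouble cover of $\PP^3$ branched along three cubic surfaces, and the preimage of a twisted cubic. For suitable cubics $C$ is close to a union of thirteen rational curves, and its normal bundle $N$ is explicit. The horseshoe is assembled from sections over these rational curves, in a blow-up of the total space of $N$.

The \emph{third} step uses the deformation of $V$ to the normal cone of $C$. In its central fiber, $N$ is disjoint from the component birational to $V$. The surgery therefore keeps this component and changes every nearby fiber.

\subsection{Background and related works}
The invariance of plurigenera is due to S.~Iitaka \cite{Ii} for surfaces and to Y.-T.~Siu \cite{S2,S3} for smooth projective families. Proofs for smooth K\"ahler families have recently appeared in \cite{LPWZ,HL}. For a degeneration which is a Moishezon morphism, S.~Takayama \cite[Theorem 1.2]{Ta} showed that $P_m(X_t)$ is at least the sum of the $m$-genera of the components of $X_0$. Hence the first assertion of Conjecture \ref{conj} implies the second. Koll\'ar \cite{K1} proved the conjecture when $X_0$ is an irreducible projective variety with canonical singularities.

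The closest earlier examples are K.~Nishiguchi's \cite{Ni}; see \cite[Subsection 3.4]{RT} for a discussion and for further examples of K.~Ueno and A.~Fujiki. These degenerations of surfaces violate Takayama's inequality, but their components have Kodaira dimension at most one. Operations such as logarithmic transformations, which change a manifold only along an analytic subset, cannot destroy the property of being of general type, by the extension theorem of Kobayashi--Ochiai \cite{KO}. The sets exchanged by our surgery are not analytic.

The surgery has several ancestors. If the horseshoe is replaced by a single saddle point, it exchanges an elliptic curve and a Hopf surface, as in H.~Tsuji's construction \cite{Ts}. Gluing by a contraction is the idea of Ma.~Kato \cite{Ka}. The general case was suggested by the fact that a Schottky group may have several cocompact domains of discontinuity in one flag manifold \cite{GW,KLP,DS}, and by A.~Guillot's compactifications of quotients of $\mathrm{SL}_2(\CC)$ \cite{Gu}. Lemma \ref{leaves} is standard horseshoe theory; compare \cite{HO}.

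\section{Preliminaries: patterns and realizations}

We first describe the input of the surgery. All norms are supremum norms.

\begin{defn}\label{pattern}
A \emph{pattern} consists of:
\begin{enumerate}[$(i)$]
\item a finite directed graph without loops, in which every vertex has at least two outgoing edges, with a distinguished vertex $o$ which has no incoming edge;
\item a real number $\theta>1$;
\item for each edge $e$, a number $\lambda_e\in\CC^*$ and an affine automorphism $\phi_e$ of $\CC^2$ with $\phi_e(\theta\overline B)\subset B$.
\end{enumerate}
The sets $\phi_e(\theta\overline B)$ attached to distinct edges with the same target are required to be disjoint. We put $B_1=\sqrt\theta B$ and $B_2=\theta B$.
\end{defn}

Fix a pattern and a small $\eta>0$. Consider a real number $R$ and points $x_e\in\CC$ with
\begin{equation}\label{thin}
R>1/\eta,\qquad |x_e|<\eta R,\qquad |x_e-x_{e'}|>1/\eta,
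\end{equation}
the last inequality being required for distinct edges with the same source. For $x\in\CC$, $w\in\CC^2$ and $1<r\le4$ set
\begin{gather*}
\zeta_e=\lambda_e(x-x_e),\qquad L_e(x,w)=(R\zeta_e,\phi_e(w)),\qquad A_e(r)=\{1/r<|\zeta_e|<r\},\\
P_i(r)=\{x: |x|<rR,\ |\zeta_e|>1/r\text{ for all edges $e$ leaving }i\}.
\end{gather*}
For the vertex $i=o$ we drop the condition $|x|<rR$ and allow $x=\infty$. We always take $\eta$ so small that the disks $\{|\zeta_e|\le4\}$ of the edges leaving a given vertex are disjoint and lie in $\{|x|<R/5\}$.

\begin{defn}\label{realization}
An \emph{$\eta$-realization} of the pattern in a complex threefold $M$ consists of numbers as in \eqref{thin} and, for each vertex $i$, an open embedding $\Phi_i$ into $M$ of a neighborhood of the closure of $P_i(4)\times B_2$, such that:
\begin{itemize}
\item[(R1)] For each edge $e:i\to j$, the map $\Phi_i$ sends the closure of $A_e(3)\times B_2$ into $\Phi_j(P_j(4)\times B_2)$, and $T_e:=\Phi_j^{-1}\Phi_i$ satisfies $|L_e^{-1}T_e-\id|<\eta$ on this closure.
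\item[(R2)] Let $i\ne j$, and let $p,p'$ be points of the closures of $P_i(2)\times B_2$ and $P_j(2)\times B_2$ with $\Phi_i(p)=\Phi_j(p')$. Then, possibly after exchanging $(i,p)$ and $(j,p')$, there is an edge $e:i\to j$ with $x(p)\in A_e(3)$.
\end{itemize}
\end{defn}

\begin{lemma}\label{extend}
Let $\cV\to\Delta$ be a holomorphic map from a complex fourfold, with fibers $V_t$, which is a submersion along an open subset $M$ of $V_0$. After shrinking $\Delta$, any $\eta$-realization in $M$ extends to $\eta$-realizations in the $V_t$, with the same $R$ and $x_e$, depending holomorphically on $t$.
\end{lemma}
\begin{proof}
The closure of $P_i(4)\times B_2$ has a Stein neighborhood in the domain of $\Phi_i$. By \cite{S1}, the image of this neighborhood has a Stein neighborhood in $\cV$ on which the projection is a submersion. There $\partial/\partial t$ lifts to a holomorphic vector field, and we compose $\Phi_i$ with its flow. By compactness, (R1) and (R2) still hold for small $t$.
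\end{proof}

\section{Horseshoe surgery}

This section is devoted to the following result.

\begin{thm}\label{surgery}
For each pattern there is $\eta_0>0$ with the following property. Let $\cV\to\Delta$ be a semi-stable degeneration of threefolds and $E$ a component of $V_0$. Assume that $E\setminus\mathrm{Sing}\,V_0$ contains an $\eta$-realization with $\eta<\eta_0$. Then, after shrinking $\Delta$, there are a semi-stable degeneration $\cX\to\Delta$ and closed subsets $\cL\subset\cV$, $\cL'\subset\cX$, nowhere dense in every fiber, such that:
\begin{enumerate}[$(i)$]
\item $\cV\setminus\cL\cong\cX\setminus\cL'$ over $\Delta$;
\item the components of $V_0$ other than $E$ are disjoint from $\cL$, and $X_0$ consists of these and one further component $E'$;
\item each $X_t$ with $t\ne0$, and also $E'$, has algebraic dimension zero and receives a locally biholomorphic map from $\PP^1\times B$.
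\end{enumerate}
\end{thm}

We extend the realization over $\Delta$ by Lemma \ref{extend}. All the maps below preserve $t$ and are holomorphic in it, and we often omit the factor $\Delta$. The constants in $O(\eta)$ depend only on the pattern.

\subsection{Straightening the transition maps}
The maps $T_e$ are defined only over annuli. We correct the charts so that the transition maps extend over disks.

\begin{lemma}\label{straight}
For small $\eta$ there are open embeddings over $\Delta$
\[
\Psi_i:P_i(3/2)\times B\times\Delta\to\cV,\qquad f_e:\{|\zeta_e|<3/2\}\times B\times\Delta\to\CC\times B\times\Delta
\]
such that:
\begin{enumerate}[$(a)$]
\item $L_e^{-1}f_e-\id$ and its first derivatives in $(x,w)$ are $O(\eta)$;
\item $\Psi_i=\Psi_jf_e$ on $A_e(4/3)\times B$ for each edge $e:i\to j$;
\item if $i\neq j$, $p\in P_i(5/4)\times B$, $p'\in P_j(5/4)\times B$ and $\Psi_i(p)=\Psi_j(p')$, then $p'=f_e(p)$ for an edge $e:i\to j$, or $p=f_e(p')$ for an edge $e:j\to i$.
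\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the Banach space of collections $\psi=(\psi_e)$ of bounded holomorphic maps
\[
\psi_e:\{|\zeta_e|>1/2\}\times B_1\times\Delta\to\CC\times\CC^2
\]
vanishing at $x=\infty$. Put $h_i=\id+\sum\psi_e$, the sum being over the edges leaving $i$. Fix $\varepsilon_0>0$, depending only on the pattern, such that $h_i$ maps $A_e(2)\times B_1$ into $A_e(3)\times B_2$ whenever $e$ leaves $i$ and $\|\psi\|<\varepsilon_0$.

Let $\|\psi\|<\varepsilon_0$. The Schwarz lemma gives $|\psi_e|\le\varepsilon_0/|2\zeta_e|$, so by \eqref{thin} we have $h_j-\id=O(\eta)$ on $\{|x|>R/5\}\times B_1$. By Cauchy's estimates and the contraction principle, $h_j$ has a right inverse $h_j^{-1}=\id+O(\eta)$ on $\{|x|>R/4\}\times B$, depending holomorphically on $\psi$. By (R1), $T_e$ takes its values in this set. So for $e:i\to j$ we may define
\[
\Theta_e(\psi)=L_e^{-1}h_j^{-1}T_eh_i-h_i\qquad\text{on }A_e(2)\times B_1 .
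\]
The linear part of $L_e^{-1}$ is bounded independently of $R$. Hence (R1) gives $\Theta_e(\psi)=O(\eta)$.

Write $\Theta_e=\Theta_e^-+\Theta_e^+$, where $\Theta_e^-$ is the sum of the terms of negative degree in the Laurent expansion in $\zeta_e$. By Cauchy's formula, $\Theta_e^-$ is $O(\eta)$ on $|\zeta_e|>1/2$ and $\Theta_e^+$ is $O(\eta)$ on $|\zeta_e|<2$. Thus $\psi\mapsto(-\Theta_e^-(\psi))_e$ is a holomorphic map from the ball $\|\psi\|<\varepsilon_0$ to a ball of radius $O(\eta)$ about $0\in\mathcal B$. By Cauchy's estimates it is a contraction of the ball $\|\psi\|\le\varepsilon_0/2$. Its fixed point $\psi$ is $O(\eta)$, and for it
\[
L_e^{-1}h_j^{-1}T_eh_i=\id+\sum_{e'\ne e}\psi_{e'}+\Theta_e^+ ,
\]
where $e'$ runs over the other edges leaving $i$. The right-hand side is holomorphic on $\{|\zeta_e|<2\}\times B_1$ and equals $\id+O(\eta)$ there. Let $f_e$ be the resulting extension of $h_j^{-1}T_eh_i$, and put $\Psi_i=\Phi_ih_i$.

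Cauchy's estimates give $(a)$. They also show that $f_e$ and $h_i$ are embeddings on the stated domains: two points with the same image are at distance $O(\eta)$, and on the segment joining them the derivative of $L_e^{-1}f_e$, or of $h_i$, is close to the identity. Along $x=\infty$ the map $h_o$ is the identity, and it is locally biholomorphic in the coordinates $(1/x,w)$. Statement $(b)$ holds by construction.

In the situation of $(c)$, condition (R2) lets us assume that $h_j(p')=T_eh_i(p)$ for an edge $e:i\to j$. Since $|x(p')|<5R/4$, we get $4/5<|\zeta_e(p)|<5/4+O(\eta)$. Then $(b)$ gives $\Psi_j(f_e(p))=\Psi_j(p')$, so $p'=f_e(p)$.
\end{proof}

\subsection{The horseshoe}
Let $U$ be the disjoint union of copies $U_i$ of $\{|x|<R\}\times B\times\Delta$, one for each vertex. For $e:i\to j$ put $D_e=f_e^{-1}(U_j)\subset U_i$. By Lemma \ref{straight}.$(a)$,
\[
\{|\zeta_e|<9/10\}\subset D_e\subset\{|\zeta_e|<11/10\}.
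\]
The sets $D_e$ are pairwise disjoint, and by Definition \ref{pattern} so are their images. Hence the $f_e$ define an open embedding
\[
f:D=\bigcup_eD_e\longrightarrow U,
\]
whose graph is closed in $U\times U$. There is a closed concentric bidisk $B'\subset B$ with $f(D)\subset\{w\in B'\}$. Therefore
\begin{equation}\label{core}
D\cap f(D)\subset U':=\{p\in U:\ |x|\le R/2,\ w\in B'\},
\end{equation}
and $U'$ is proper over $\Delta$.

An \emph{orbit} is a maximal sequence of consecutive iterates. Its \emph{itinerary} is the path in the graph recording the sets $D_e$ which it visits. Let $U_k^{\pm}$ be the open set where $f^{\pm k}$ is defined, and put $K^\pm=\bigcap_kU_k^\pm$. Both $K^+$ and $K^-$ are unions of orbits. By \eqref{core}, all the points of an orbit, except possibly the first and the last, lie in $U'$. Passing to convergent subsequences and using that the graph of $f$ is closed, we get
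\begin{equation}\label{closure}
\overline{U^\pm_{k+1}}\subset U^\pm_k ,
\end{equation}
with closures taken in $U$. In particular $K^\pm$ is closed.

\begin{lemma}\label{leaves}
Let $\eta$ be small and restrict everything to a fixed $t$.
\begin{enumerate}[$(i)$]
\item Given an infinite path starting at $i$, the points of $U_i$ with this forward itinerary form a holomorphic graph $x=\chi(w)$ over $B$, called a \emph{vertical leaf}.
\item Given an infinite path ending at $i$, the points of $U_i$ with this backward itinerary form a holomorphic graph $w=\chi(x)$ over $\{|x|<R\}$, called a \emph{horizontal leaf}.
\item A vertical and a horizontal leaf in $U_i$ meet in exactly one point.
\item There is $\gamma<1$ such that two points whose itineraries agree for $k$ steps in both directions are at distance at most $2R\gamma^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{straight}.$(a)$, the relation $f_e(x,w)=(x',w')$ on $D_e$ can be solved in the form $(x,w')=G_e(x',w)$, where
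\[
G_e:\{|x'|<R\}\times B\to\{|x|\le R/2\}\times B'
\]
is holomorphic. The linear part of $\phi_e$ has norm less than $1/\theta$, so $G_e$ has Lipschitz constant at most $\gamma=1/\theta+O(\eta)<1$. An orbit with itinerary $(e_k)$ is a solution of
\[
(x_k,w_{k+1})=G_{e_k}(x_{k+1},w_k).
\]
This is a fixed point equation for a contraction of a space of bounded sequences. It has a unique solution, which depends holomorphically on $w_0$ if the path is indexed by $k\ge0$, and on $x_0$ if it is indexed by $k<0$. There is no parameter if the path is indexed by $\ZZ$. This proves $(i)$--$(iii)$. In $(iv)$, the distances $d_l$ between the $l$-th iterates satisfy $d_l\le\gamma\max(d_{l-1},d_{l+1})$ for $|l|<k$.
\end{proof}

The backward itinerary is thus continuous and injective on each slice $K^-\cap\{x=x_0\}$, so these slices are totally disconnected. The same holds for the slices $K^+\cap\{w=w_0\}$. It follows that in every fiber
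\begin{equation}\label{nonsep}
\text{$K^\pm$ is nowhere dense, and $K^-$ disconnects no connected open set.}
\end{equation}

\subsection{Construction of the new family}
By Lemma \ref{straight}.$(c)$, the $\Psi_i$ define an injective map $U\setminus D\to\cV$. Every orbit in $U\setminus K^+$ meets $U\setminus D$ exactly once, at its last point. So this map extends uniquely to a map
\[
\Psi:U\setminus K^+\to\cV
\]
whose nonempty fibers are the orbits. If $f^k(p)\in U_i\setminus D$, then $\Psi=\Psi_if^k$ near $p$; when $f^k(p)$ lies on the boundary of $D$, this follows from Lemma \ref{straight}.$(b)$. Hence $\Psi$ is locally biholomorphic.

Put $W^\pm=U'\setminus U_2^\pm$. This set is proper over $\Delta$ and is contained in $U\setminus K^\pm$. Consider an orbit with at least three points. If it has a last point, then its penultimate point lies in $W^+$. If it has a first point, then its second point lies in $W^-$. In particular
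\[
\cL:=\Psi(K^-\setminus K^+)=\Psi(W^+\cap K^-)
\]
is proper over $\Delta$, and $\Psi^{-1}(\cL)=K^-\setminus K^+$. Define
\[
\cX=\big((\cV\setminus\cL)\sqcup(U\setminus K^-)\big)/\sim,
\]
where $\sim$ is generated by $p\sim f(p)$ and $p\sim\Psi(p)$. As these maps are locally biholomorphic, the quotient map is open.

\begin{lemma}\label{proper}
The space $\cX$ is a Hausdorff complex manifold, and it is proper over $\Delta$.
\end{lemma}
\begin{proof}
We first show that $\sim$ is closed. Suppose that $p_l\to p$ and $f^{k_l}(p_l)\to p'$ in $U\setminus K^-$, with $k_l\ge0$. If $(k_l)$ were unbounded, \eqref{closure} would give $p'\in K^-$. So we may assume that $k_l=k$ is constant. Then $p'=f^k(p)$, by \eqref{core} and the closedness of the graph of $f$.

Suppose next that $p_l\notin K^+$, that $p_l\to p\in U\setminus K^-$, and that $\Psi(p_l)\to v\in\cV\setminus\cL$. If $p\in K^+$, the number of forward iterates of $p_l$ tends to infinity. By \eqref{closure}, the penultimate points of these orbits then accumulate at a point of $W^+\cap K^-$, and $v\in\cL$. This is impossible, so $p\notin K^+$ and $v=\Psi(p)$. Thus $\sim$ is closed, and $\cX$ is Hausdorff.

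The first argument, applied with $p'=p$, also shows that the quotient map is injective near each $p\in U\setminus K^-$: otherwise $p$ would be periodic, hence in $K^-$. The quotient map is injective on $\cV\setminus\cL$ as well. It therefore provides holomorphic charts on $\cX$.

Finally, take a sequence in $\cX$ over a compact subset of $\Delta$. Assume first that it lies in $\cV\setminus\cL$. A subsequence converges to some $v\in\cV$, and we are done if $v\notin\cL$. Otherwise $v=\Psi(p)$ with $p\in K^-$, and almost all the terms have the form $\Psi(p_l)$ with $p_l\in U_2^-\setminus K^-$. They are then represented by points of $W^-$. The points of $\cX$ outside $\cV\setminus\cL$ are the orbits in $K^+\setminus K^-$, and they too are represented in $W^-$. Since $W^-\subset U\setminus K^-$ is proper over $\Delta$, a convergent subsequence exists in every case.
\end{proof}

\subsection{Proof of Theorem \ref{surgery}}
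Let $\cL'$ be the image of $K^+\setminus K^-$ in $\cX$. Its complement is $\cV\setminus\cL$, and $\cX\to\Delta$ is a submersion near it. The set $\cL\cap V_0$ lies in $E\setminus\mathrm{Sing}\,V_0$. By \eqref{nonsep}, $\cL$ and $\cL'$ are nowhere dense in the fibers, and the manifolds $E\setminus\cL$ and $V_t\setminus\cL$, for $t\ne0$, are connected. Together with Lemma \ref{proper}, this shows that $\cX\to\Delta$ is a semi-stable degeneration satisfying $(i)$ and $(ii)$.

For $(iii)$, fix $t$ and let $X$ be $X_t$ if $t\ne0$ and $E'$ if $t=0$. As $o$ has no incoming edge, $U_o$ does not meet $K^-$, so it maps to $X$. By Lemma \ref{straight}.$(c)$, the set $\Psi_o(\{R/2<|x|\le\infty\}\times B)$ does not meet $\cL$, so it lies in $X$. The two maps agree on $\{R/2<|x|<R\}\times B$. They glue to a locally biholomorphic map $\PP^1\times B\to X$.

Now let $F$ be a meromorphic function on $X$, and pull it back to $U\setminus K^-$. This set contains $\{|x|<R\}\times(B\setminus B')$ in each $U_i$. Since $\dim B=2$, the Hartogs--Levi theorem extends $F$ meromorphically from there to $U_i$. By \eqref{nonsep}, the extension agrees with $F$ on $U_i\setminus K^-$ and satisfies $F\circ f=F$ on $D$.

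Choose a strongly connected component $I_0$ of the graph which no edge leaves, and a vertex $i\in I_0$. Every vertex has at least two outgoing edges, so $I_0$ contains uncountably many infinite paths starting at $i$, and uncountably many ending at $i$. Let $K_0\subset U_i$ be the set of points whose itinerary is a two-sided infinite path in $I_0$. Let $J\subset U_i$ be the indeterminacy set of $F$, which has dimension at most one. By Lemma \ref{leaves}.$(iii)$, uncountably many horizontal leaves meet $K_0$ in an uncountable set. If $K_0\subset J$, then $J$ would contain all these disjoint curves, which is absurd. So there is a point $p\in K_0\setminus J$.

Uncountably many infinite paths starting at $i$ contain every finite path of $I_0$. Let $\Sigma$ be the vertical leaf of such a path. By Lemma \ref{leaves}.$(iv)$, a subsequence of $f^k|_\Sigma$ converges uniformly to $p$. Since $F\circ f^k=F$, the function $F$ has the value $F(p)\in\PP^1$ on all of $\Sigma$. Thus one level set of $F$ in $U_i$ contains uncountably many disjoint surfaces. Hence $F$ is constant on $U_i$, and so on $X$. \qed

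\section{Horseshoes near a curve in a threefold of general type}

We now produce the input for Theorem \ref{surgery}.

\begin{thm}\label{existence}
There is a pattern with the following property. For every small $\eta>0$ there are a smooth projective threefold $\widetilde V$ of general type, a smooth connected curve $C\subset\widetilde V$ with normal bundle $N$, and finitely many smooth algebraic curves $\Pi_c\subset N_c$ in distinct fibers of $N$, such that the blow-up $\widehat N$ of the total space of $N$ along these curves contains an $\eta$-realization.
\end{thm}

\subsection{The threefold and the normal bundle}
Let $\Gamma\subset\PP^3$ be a twisted cubic with affine coordinate $\tau$. Recall that its ideal is generated by quadrics, that cubic forms restrict onto $H^0(\Gamma,\cO_{\PP^1}(9))$, and that $N_{\Gamma/\PP^3}\cong\cO_{\PP^1}(5)^{\oplus2}$. For small $s>0$ choose general cubic forms $F_1,F_2,F_3$ subject to
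\[
F_j|_\Gamma=\prod_{b=1}^9(\tau-b-js).
\]
The base locus of the $j$-th linear system consists of nine points of $\Gamma$. At these points $\{F_j=0\}$ is transverse to $\Gamma$ and the other two forms do not vanish. By Bertini's theorem, the three cubic surfaces form a divisor with simple normal crossings.

Let $\nu:V\to\PP^3$ be the normalization of $\PP^3$ in the field obtained by adjoining $\sqrt{F_1/F_3}$ and $\sqrt{F_2/F_3}$. This $(\ZZ/2)^2$-cover is branched along the three cubics, with three distinct inertia groups. It is smooth except over the $27$ triple points, where it has the terminal singularity $\CC^3/\{\pm1\}$. The ramification formula gives
\[
2K_V\sim\nu^*\cO_{\PP^3}(-8+9)=\nu^*\cO_{\PP^3}(1).
\]
So the blow-up $\widetilde V$ of the $27$ singular points is a smooth projective threefold of general type. The curve $C=\nu^{-1}(\Gamma)$ is smooth and connected, it avoids the singular points, and its normal bundle is $N=\nu^*\cO_{\PP^1}(5)^{\oplus 2}$.

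We describe $(C,N)$ by a model independent of $s$. Let $\xi:Q\to\PP^1$ be the cover defined by $\sqrt{(\xi-1)/(\xi-3)}$ and $\sqrt{(\xi-2)/(\xi-3)}$. By the Hurwitz formula $Q\cong\PP^1$. The function $\xi$ has four simple poles $q_1,\dots,q_4$, corresponding to the signs of the two square roots. Take copies $\Gamma_1,\dots,\Gamma_4$ of $\Gamma$ and $Q_1,\dots,Q_9$ of $Q$, and identify the point $\tau=b$ of $\Gamma_g$ with the point $q_g$ of $Q_b$. We call this point the \emph{node} $(g,b)$. On its two branches we use the local coordinates
\[
\alpha=\tau-b\ \text{ on }\Gamma_g,\qquad\alpha=1/\xi\ \text{ on }Q_b .
\]
The \emph{model bundles} are $\cO(1)\oplus\cO$ on $\Gamma_g$, with fiber coordinates $(u,y)$, and $\cO\oplus\xi^*\cO(1)$ on $Q_b$, with fiber coordinates $(z,v)$. Here $u$ and $v$ refer to the standard trivialization of $\cO(1)$ over $\CC$. Given constants $c_1,\dots,c_9$, we use $(z,y)$ as fiber coordinates near the node $(g,b)$ on both branches, by setting
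\begin{equation}\label{zy}
z=u+c_by\ \text{ on }\Gamma_g,\qquad y=v/\xi\ \text{ on }Q_b .
\end{equation}

\begin{lemma}\label{plumb}
There are arbitrarily small constants $c_1,\dots,c_9$ such that, for all small $s$, the bundle $N\to C$ is obtained from the model bundles as follows. Remove the disks $|\alpha|\le\sqrt s/10$ from both branches of every node, and glue the branches over $\sqrt s/10<|\alpha|<10\sqrt s$ by
\[
(\alpha,z,y)\longmapsto(s/\alpha,z,y).
\]
\end{lemma}
\begin{proof}
The functions $F_j/F_3$ have single-valued square roots on $\Gamma\setminus\bigcup_b\{|\tau-b|\le4s\}$. So over this set $C$ consists of four disjoint sheets, which we view inside the $\Gamma_g$. Over $|\tau-b|<1/2$, the substitution $\xi=(\tau-b)/s$ identifies $C$ with an open subset of $Q$, because the remaining factors of $F_j$ have square roots there. This gives the stated description of $C$.

The vector $\mathbf m=(1,\tau^4)$ defines a subbundle $\cO(1)\subset\cO(5)^{\oplus2}$. Choose polynomials $n_1,n_2$ of degree at most $5$ with $n_2-\tau^4n_1=\prod_b(\tau-b)$, and let $\mathbf n$ be a nonzero constant multiple of the section $(n_1,n_2)$. Then $(u,y)\mapsto u\mathbf m+y\mathbf n$ is an isomorphism $\cO(1)\oplus\cO\to\cO(5)^{\oplus2}$ outside $\{1,\dots,9\}$. We have $\mathbf n(b)=c_b\mathbf m(b)$ for constants $c_b$, which we can make small by scaling $\mathbf n$. Over $|\tau-b|<1/2$, the vectors $\mathbf m$ and $\mathbf n_b=(\mathbf n-c_b\mathbf m)/(\tau-b)$ form a frame. We define $(z,v)$ there by writing a normal vector as $z\mathbf m+sv\,\mathbf n_b$. Comparing with $u\mathbf m+y\mathbf n$ gives $z=u+c_by$ and $v=\xi y$.
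\end{proof}

\subsection{An arithmetic lemma}
For integers $0\le a\le9$ put $\omega_a=\sqrt{1+a^2}$, and consider the section
\[
\mu_a(\tau)=(1+a\tau)/\omega_a
\]
of $\cO(1)$. By the Cauchy--Schwarz inequality there is $\varrho<1$ such that
\begin{equation}\label{peak}
\mu_a(a)=\omega_a,\qquad 0<\mu_a(b)\le\varrho\,\omega_b\quad\text{for }b\in\{1,\dots,9\}\setminus\{a\}.
\end{equation}
This will give the contraction in the $z$-direction. The next lemma will keep apart the charts which enter the same $Q_b$ through different nodes.

\begin{lemma}\label{crt}
There are finite sets $\Lambda_b\subset\ZZ$ with partitions $\Lambda_b=\Lambda_{b,1}\sqcup\dots\sqcup\Lambda_{b,4}$, for $1\le b\le9$, such that $1\in\Lambda_{b,1}$ for all $b$ and the following holds. For all $1\le a\le9$, $k\in\Lambda_a$ and $1\le g\le4$, there is a polynomial $\ell(\tau)$ of degree at most one with $\ell(a)=k$ and $\ell(b)\in\Lambda_{b,g}$ for every $b\ne a$.
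\end{lemma}
\begin{proof}
Take distinct primes $m_1,\dots,m_9>9$. Put $m=m_1\cdots m_9$, $H=8m/(1-\varrho)$ and
\[
\Lambda_{b,g}=\{k\in\ZZ:\ k\equiv g\bmod m_b,\ |k|\le H\omega_b\}.
\]
We look for $\ell(\tau)=k+\beta(\tau-a)$ with $\beta\in\ZZ$. By the Chinese remainder theorem, the congruences $\ell(b)\equiv g\bmod m_b$ for $b\neq a$ hold for all $\beta$ in some residue class modulo $m$. Choose $\beta$ in this class within distance $m$ of $ka/(1+a^2)$. Then $|\ell(b)-k\mu_a(b)/\omega_a|\le8m$. By \eqref{peak}, $|\ell(b)|\le\varrho H\omega_b+8m\le H\omega_b$.
\end{proof}

\subsection{The pattern}\label{thepattern}
Each vertex of our graph has a \emph{carrier}, which is one of the thirteen rational curves, and an \emph{entrance}, which is a point of the carrier. The other nodes on the carrier are its \emph{exits}. The vertices are:
\begin{itemize}
\item the \emph{$Q$-vertices} $(b,k)$ with $k\in\Lambda_b$. The carrier is $Q_b$, and the entrance is the node $(g,b)$ for which $k\in\Lambda_{b,g}$;
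\item the \emph{$\Gamma$-vertices} $i=(g,a,k)$ with $k\in\Lambda_a\setminus\Lambda_{a,g}$. The carrier is $\Gamma_g$ and the entrance is the node $(g,a)$. We fix a polynomial $\ell_i$ as in Lemma \ref{crt};
\item one more $\Gamma$-vertex $o=(1,0,1)$, with carrier $\Gamma_1$, entrance $\tau=0$ and $\ell_o=1$.
\end{itemize}
The edges are $(a,k)\to(g,a,k)$ for $k\in\Lambda_a\setminus\Lambda_{a,g}$, and $i=(g,a,k)\to(b,\ell_i(b))$ for $b\in\{1,\dots,9\}\setminus\{a\}$. So a vertex has one outgoing edge for each exit, and this exit is the entrance of the target. Every vertex has at least three outgoing edges, and $o$ has no incoming edge.

Put $\delta'=1/100$ and choose $\delta$ with $\varrho\delta'<\delta<\delta'$. Choose $\varepsilon>0$ and a point $y_i\in\CC$ for each $\Gamma$-vertex, so that the disks $|y-y_i|\le3\varepsilon$ are pairwise disjoint and lie in $|y|<1/2$. To each vertex $i$ we attach a family of sections of the model bundle over its carrier, with parameter $w=(w_1,w_2)$. We call it the \emph{box} of $i$:
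\begin{align}
u&=\ell_i+\delta'\mu_aw_1,& y&=y_i+2\varepsilon w_2&&\text{for }i=(g,a,k),\label{boxG}\\
z&=k+\delta\omega_bw_1,& v&=v_i+v_i'w_2&&\text{for }i=(b,k).\label{boxQ}
\end{align}
Here $v_i$ and $v_i'$ are sections of $\xi^*\cO(1)\cong\cO_{\PP^1}(4)$, that is, rational functions on $Q$ with at most simple poles at $q_1,\dots,q_4$ and no other poles. We choose them so that $(v_i/\xi,v_i'/\xi)$ equals $(0,1)$ at the entrance, and $(y_j,\varepsilon)$ at the exit of the edge $i\to j$. After adding a general constant to $v_i'$, its four zeros are simple. They are not nodes.

For an edge $e:i\to j$, define $w'=\phi_e(w)$ by requiring that the sections of the two boxes with parameters $w$ and $w'$ have the same value $(z,y)$ at the node of $e$. By \eqref{zy}, \eqref{boxG} and \eqref{boxQ},
\begin{align*}
\phi_e(w)&=\Big(\frac{\delta}{\delta'}w_1-\frac{c_a(y_j+\varepsilon w_2)}{\delta'\omega_a},\ \frac{w_2}2\Big)&&\text{for }(a,k)\to j=(g,a,k),\\
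\phi_e(w)&=\Big(\frac{\delta'\mu_a(b)}{\delta\omega_b}w_1+\frac{c_b(y_i+2\varepsilon w_2)}{\delta\omega_b},\ y_i+2\varepsilon w_2\Big)&&\text{for }i=(g,a,k)\to(b,\ell_i(b)).
\end{align*}
These are affine automorphisms, and by \eqref{peak} the coefficients of $w_1$ lie in $(0,1)$. Fix $\theta\in(1,3/2)$ so close to $1$, and the $c_b$ of Lemma \ref{plumb} so small, that $\phi_e(\theta\overline B)\subset B$ for all $e$ and $|c_b|<1/100$. A $\Gamma$-vertex has at most one incoming edge. The edges arriving at a $Q$-vertex come from distinct $\Gamma$-vertices, so their images are separated by the second coordinate.

For each vertex $i\ne o$ choose an isomorphism $\chi_i$ from its carrier to $\PP^1$ with $\chi_i=1/\alpha+O(1)$ at the entrance, and put $\chi_o=1/\tau$. For an edge $e$ leaving $i$, let $\chi_e$ be the value of $\chi_i$ at the corresponding exit, and define $\lambda_e\in\CC^*$ by the expansion
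\begin{equation}\label{lambda}
\lambda_e(\chi_i-\chi_e)=\alpha+O(\alpha^2)
\end{equation}
at that exit. We have now defined a pattern, and it does not depend on $s$.

We record two separation properties of the boxes, for $w$ in a small closed bidisk containing $\overline{B_2}$ in its interior.
\begin{itemize}
\item[(S1)] Distinct boxes on $\Gamma_g$ lie over disjoint closed disks in the $y$-line. Distinct boxes on $Q_b$ lie over disjoint closed disks in the $z$-line.
\item[(S2)] If a box on $\Gamma_g$ and a box on $Q_b$ are not joined by an edge, then their $z$-coordinates at the node $(g,b)$ differ by at least $1/2$.
\end{itemize}
Indeed, the $z$-coordinate of the box $(b,k)$ is within $1/4$ of $k$. The $z$-coordinate of a box $i$ on $\Gamma_g$ at the node $(g,b)$ is within $1/4$ of the integer $\ell_i(b)$. The vertices $i$ and $(b,\ell_i(b))$ are always joined by an edge, in one direction or the other.

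\subsection{Proof of Theorem \ref{existence}}
A box fails to be an embedding over the zeros of $\mu_a$ or $v_i'$. We repair this by blowing up.

Write $(h,\sigma)$ for $(y,u)$ on $\Gamma_g$ and for $(z,v)$ on $Q_b$. In the box of $i$, one parameter is an affine function of $h$, which ranges over a closed disk $\Delta_i$. If $w_*$ is the other parameter, then $\sigma=\sigma_i+\sigma_i'w_*$, where $\sigma_i,\sigma'_i$ are sections of a line bundle of degree $1$ or $4$. The zeros of $\sigma_i'$ are simple and are not nodes.

Let $c$ be a zero of some $\sigma'_i$, and trivialize the line bundle at $c$. By (S1) and Runge's theorem, for any $\varepsilon'\in(0,1)$ there is a polynomial $\varphi_c(h)$ with the following properties, for all vertices $i$ whose carrier contains $c$. If $\sigma_i'(c)=0$, then $|\varphi_c-\sigma_i(c)|<\varepsilon'$ on $\Delta_i$. If $\sigma_i'(c)\neq0$, then $|\varphi_c|$ exceeds a prescribed large constant on $\Delta_i$. Let $\Pi_c$ be the curve $\{\sigma=\varphi_c(h)\}$ in the fiber over $c$.

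For each zero $c$ of $\sigma_i'$, choose a section $\sigma_{i,c}$ with value $1$ at $c$ and $0$ at the other zeros of $\sigma_i'$. In the box of $i$, replace $\sigma_i$ by
\[
\sigma_i+\sum_{\sigma_i'(c)=0}\big(\varphi_c(h)-\sigma_i(c)\big)\sigma_{i,c}.
\]
This moves the box by $O(\varepsilon')$, with a constant independent of the polynomials $\varphi_c$. If $\sigma'_i(c)\ne0$, the new box misses $\Pi_c$, provided that the large constant above was taken large enough. If $\sigma'_i(c)=0$ and $\beta$ is a local coordinate centered at $c$, then on the new box
\[
\frac{\sigma-\varphi_c(h)}{\beta}=\frac{\sigma_i'}{\beta}\,w_*+(\text{a holomorphic function of $\beta$ and $h$}).
\]
The left-hand side, together with $\beta$ and $h$, is a coordinate system on a chart of the blow-up along $\Pi_c$, and $\sigma_i'/\beta$ does not vanish near $c$. Hence each box lifts to an open embedding of the product of its carrier and a neighborhood of $\overline{B_2}$ into the blow-up of the model bundle along the curves $\Pi_c$. By (S1), distinct boxes on the same carrier have disjoint images.

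For small $s$ the points $c$ lie outside the disks $|\alpha|\le10\sqrt s$. So by Lemma \ref{plumb} the blown-up model bundles glue to a blow-up $\widehat N$ of $N$ of the required kind. Put
\[
R=1/s,\qquad x=\chi_i/\sqrt s,\qquad x_e=\chi_e/\sqrt s .
\]
Then \eqref{thin} holds for small $s$. By \eqref{lambda} and the choice of $\chi_i$, the set $P_i(r)$ is the carrier of $i$ with a disk of radius $(1/r+o(1))\sqrt s$ in the coordinate $\alpha$ removed around each node. Thus the boxes define open embeddings $\Phi_i$ into $\widehat N$ of neighborhoods of the closures of $P_i(4)\times B_2$.

Let $e:i\to j$ be an edge and write $T_e(x,w)=(x',w')$ over the closure of $A_e(3)$. Let $\alpha$ be the coordinate at the exit of $i$, so that $s/\alpha$ is the coordinate at the entrance of $j$. Both have size comparable to $\sqrt s$. Therefore
\[
\zeta_e=\frac{\alpha}{\sqrt s}+O(\sqrt s),\qquad\frac{x'}R=\sqrt s\,\chi_j=\frac{\alpha}{\sqrt s}+O(\sqrt s),\qquad w'=\phi_e(w)+O(\varepsilon')+O(\sqrt s).
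\]
Choosing first $\varepsilon'$ and then $s$ small, we obtain (R1).

Finally, suppose that $\Phi_i(p)=\Phi_j(p')$ as in (R2). The carriers of $i$ and $j$ are then distinct, so the common point lies over the annulus glued at a node. The two coordinates $\alpha$ have product $s$, and each has modulus at least $(1/2+o(1))\sqrt s$. So each has modulus at most $(2+o(1))\sqrt s$. For small $\varepsilon'$ and $s$, (S2) shows that $i$ and $j$ are joined by an edge, say $e:i\to j$, and then $x(p)\in A_e(3)$. This is (R2). \qed

\subsection{Proofs of Theorem \ref{main} and its corollaries}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Take the pattern of Theorem \ref{existence} and the number $\eta_0$ of Theorem \ref{surgery}. Apply Theorem \ref{existence} with some $\eta<\eta_0$. Let $\cV_1\to\CC$ be the blow-up of $\widetilde V\times\CC$ along $C\times\{0\}$. Its central fiber is the union of $\mathrm{Bl}_C\widetilde V$ and $\PP(N\oplus\cO_C)$. The complement of the first component in this fiber is $N$, and the projection is a submersion along $N$.

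We extend each curve $\Pi_c$ to a surface in $\cV_1$. Choose a smooth surface $S\subset\widetilde V$ through $c$ and transverse to $C$, and an affine open subset $S^\circ\subset S$ containing $S\cap C$. Let $G=0$ be the reduced equation of $\Pi_c$ in linear coordinates on $N_c=T_cS$, of degree $d$ and with leading form $G_d$. Choose a morphism $\mathbf z:S^\circ\to\CC^2$ which vanishes at $c$, whose differential at $c$ gives these coordinates, and with $G_d(\mathbf z)\ne0$ at the other points of $S\cap C$. Let $\mathcal P_c\subset\cV_1$ be the closure of
\[
\{t^dG(\mathbf z/t)=0,\ t\ne0\}\subset S^\circ\times\CC .
\]
Its image in $\widetilde V\times\CC$ meets $C\times\{0\}$ only at $(c,0)$. Near $N_c$, the functions $(\mathbf z/t,t)$ are coordinates on the strict transform of $S\times\CC$, and $\mathcal P_c$ is defined there by $G=0$. So near $N$ the surfaces $\mathcal P_c$ are pairwise disjoint and smooth over $\CC$, and $\mathcal P_c\cap N=\Pi_c$.

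Blow up the union of the $\mathcal P_c$. The new central fiber contains $\widehat N$ as an open subset along which the projection is a submersion. Now take a log resolution and perform a semi-stable reduction \cite[pp.~53--54]{KKMS}. The resolution can be chosen to be an isomorphism near $\widehat N$, and the base change, normalization and toroidal modifications which follow do not change $\widehat N$. Over a small disk we obtain a projective semi-stable degeneration $\cV\to\Delta$ whose smooth fibers are birational to $\widetilde V$. Its central fiber has a component $E$ with $\widehat N\subset E\setminus\mathrm{Sing}\,V_0$. It has another component birational to $\widetilde V$, since $\mathrm{Bl}_C\widetilde V$ had multiplicity one.

Theorem \ref{surgery} gives a semi-stable degeneration $\cX\to\Delta$ in which only $E$ has been replaced. This proves $(i)$, $(ii)$ and the first part of $(iii)$. An $m$-canonical form on $X_t$ pulls back to zero on $\PP^1\times B$. It therefore vanishes on an open subset of $X_t$, and so everywhere.
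\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor-n} and \ref{cor-open}]
Let $Y$ be a projective manifold of general type of dimension $n-3$, a point if $n=3$. The central fiber of $\cX\times Y\to\Delta$ has a projective component birational to $\widetilde V\times Y$, which is of general type. For $t\ne0$ we have $\kappa(X_t\times Y)=-\infty$ and $a(X_t\times Y)=n-3$. In particular the morphism is not Moishezon over any disk. This proves Corollary \ref{cor-n}. For Corollary \ref{cor-open}, take $V_t$ and $X_t$ with $t\ne0$, and use Theorem \ref{surgery}.$(i)$.
\end{proof}

\end{document}
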